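\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Arm}{\mathrm{Arm}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Bad}{\mathcal{B}}

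\begin{document}

\title[Spinodal decomposition is bicontinuous]{Spinodal decomposition is bicontinuous\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Percolation; Cahn--Hilliard equation; phase transition}
\subjclass[2020]{60K35; 35K35; 35R60}

\begin{abstract}
We consider the Cahn--Hilliard equation on $\R^3$, started from a bounded, non-degenerate random perturbation of a constant composition $m$. Since Cahn's work of 1965, both phases have been expected to percolate when $m$ is close to the critical value $0$. We prove this for the full nonlinear equation. On any compact interval of positive times, and for all small enough $|m|$, each of the two phases and the interface between them almost surely has an unbounded component. On a large torus, both phases wrap around with high probability. We do not prove that the unbounded components are unique.

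The proof has three parts: (i) the level sets of any continuous function of i.i.d.\ uniform variables have a sharp phase transition, whether or not the function is monotone; (ii) by backward uniqueness, the points at which the solution and its gradient are both small form a subcritical set; and (iii) a three-colour covering argument turns these two facts and the sign symmetry into percolation at a strictly positive level.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the connectivity of the two phases that the Cahn--Hilliard equation produces from a random initial state. As a percolation model, the solution at a fixed time has none of the usual structure:
\begin{itemize}
\item it is not a monotone function of the initial noise, and no FKG inequality is available;
\item it is not Gaussian, and it has no known Markov or finite energy property.
\end{itemize}
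Our proofs rest instead on
\[
\textit{continuity in the noise},\qquad \textit{sign symmetry},\qquad \textit{backward uniqueness}.
\]
The first of these already forces a sharp phase transition. We state that result separately in Section~\ref{ss:sharp}, since it has nothing to do with the equation.

\subsection{Percolation in spinodal decomposition}
The Cahn--Hilliard equation \cite{CH58}
\begin{equation}\label{e:ch}
\partial_t u=\Delta\big(-\Delta u+F'(u)\big),\qquad t>0,\ x\in\R^d,
\end{equation}
describes the local composition $u$ of a binary mixture. The classical potential is $F(u)=\frac14(u^2-1)^2$. For this potential the constant state $m$ is unstable when $|m|<1/\sqrt3$, and random fluctuations grow into a pattern formed by the phases $\{u>0\}$ and $\{u<0\}$. The process is called \textit{spinodal decomposition}.

Cahn \cite{Cah65} approximated the early pattern by a random superposition of plane waves, and observed numerically that both phases are interconnected. It has since become a standard part of the physical theory that the pattern is \textit{bicontinuous}:
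\begin{equation}\label{e:pred}
\text{for $d=3$ and $m$ near $0$, both $\{u>0\}$ and $\{u<0\}$ have an unbounded component.}
\end{equation}
The window of bicontinuity is reported to cover volume fractions from roughly $0.3$ to $0.7$ in three dimensions, and to have zero width in two \cite{CT18}. Simulations find bicontinuous structures down to a volume fraction of $0.36$, even late in the coarsening stage \cite{KTV09}.

To our knowledge, \eqref{e:pred} has not been proved at any positive time, even for $m=0$. The mathematical literature on spinodal patterns explains their wavelength during the initial, nearly linear stage \cite{MW00,BBW15}, while their topology has been studied by computation \cite{GMW05}. The closest rigorous results concern Gaussian fields. In the plane, the critical level of such a field is zero under weak assumptions \cite{MRV}. For $d\ge3$, Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV} proved that both signs percolate if the field is positively correlated and the correlations decay fast. Their theorem does not cover even the linearisation of \eqref{e:ch} started from white noise. Its spectral density $e^{2t(|\omega|^2-|\omega|^4)}$ is not maximal at the origin, so its covariance changes sign.

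Two difficulties stand out for the nonlinear equation.
\begin{enumerate}
\item \textbf{There is no comparison principle.} Raising the initial data can lower the solution. The usual differential inequalities of percolation theory need either monotonicity in the noise or a shift of the noise that changes the level, and we have neither.
\item \textbf{Symmetry alone only gives criticality.} The symmetry $u\mapsto-u$ at $m=0$ is present in the plane as well. To prove \eqref{e:pred} one has to extract a strict gain from the third dimension. In lattice models this is done by local modifications of the configuration \cite{CR85}, but a solution of \eqref{e:ch} cannot be modified locally.
\end{enumerate}

\subsection{Bicontinuity near the critical composition}
Let $Q=[0,1]^d$. We equip $\Omega=[-1,1]^{\Z^d\times\N}$ with the product topology, and with the measure $\Pro$ under which the coordinates $\xi_{z,k}$ are independent and uniform. Our initial data are
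\begin{equation}\label{e:data}
u(0,x)=m+\sum_{z\in\Z^d}\sum_{k\in\N}\xi_{z,k}\,\varphi_k(x-z).
\end{equation}

\begin{assumption}\label{as}
The dimension is $d\ge3$, and the following hold.
\begin{itemize}
\item (Potential) Either $d=3$ and $F(u)=\frac14(u^2-1)^2$, or $F$ is any smooth even function with $F''$ bounded.
\item (Bounded noise) The $\varphi_k$ are measurable, vanish outside $Q$, and satisfy $\sum_k\|\varphi_k\|_\infty<\infty$.
\item (Non-degeneracy) The linear span of the $\varphi_k$ is dense in $L^2(Q)$.
\end{itemize}
\end{assumption}

\begin{example}
Simulations usually start from independent uniform values in the cells of a grid, which corresponds to a single function $\varphi_1=a\mathbf 1_Q$. Assumption~\ref{as} holds once we add the other Haar functions of $Q$, with non-zero summable amplitudes that may be as small as we like.
\end{example}

For every $\xi\in\Omega$, the problem \eqref{e:ch}, \eqref{e:data} has a unique mild solution that is bounded on bounded time intervals, and this solution is smooth for $t>0$ (Appendix~\ref{a:pde}). We denote it by $u^m(t)$, or by $u^m_\xi(t)$.

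\begin{theorem}[Bicontinuity]\label{t:main}
Suppose that Assumption~\ref{as} holds, and let $0<t_0<t_1<\infty$. There exist $m_0,\eps>0$ such that, almost surely, for all $t\in[t_0,t_1]$ and $|m|\le m_0$, each of the sets
\[
\{u^m(t)>\eps\},\qquad \{u^m(t)<-\eps\},\qquad \{u^m(t)=0\}
\]
has an unbounded connected component. In particular, for $m=0$, almost surely both phases and the interface percolate at every time $t>0$.
\end{theorem}

Neither the noise nor the time is assumed to be small. Since $m$ may have either sign, the theorem also shows that the minority phase percolates.

We also treat periodic boxes. For an integer $L$, let $\Pro_L$ be the law of an $L\Z^d$-periodic element of $\Omega$ whose coordinates within one period are independent and uniform. Under $\Pro_L$, the function $u^m$ solves \eqref{e:ch} on the torus $\Tor_L=\R^d/L\Z^d$.

\begin{theorem}[Both phases wrap around the torus]\label{t:torus}
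In the setting of Theorem~\ref{t:main}, there exist $m_0,\eps,C>0$ such that the following holds for every $L\ge2$, with $\Pro_L$-probability at least $1-C/\log L$. For all $t\in[t_0,t_1]$ and $|m|\le m_0$, each of the sets $\{u^m(t)>\eps\}$ and $\{u^m(t)<-\eps\}$ contains a non-contractible loop of $\Tor_L$.
\end{theorem}

\subsection{Sharpness without monotonicity}\label{ss:sharp}
For $y\in\Z^d$, define the shift $\tau_y$ by $(\tau_y\xi)_{z,k}=\xi_{z+y,k}$.

\begin{definition}
A \textit{continuous factor} is a map $\xi\mapsto f_\xi$ from $\Omega$ to $C(\R^d)$ that is continuous for the topology of locally uniform convergence and satisfies $f_{\tau_y\xi}=f_\xi(\cdot+y)$ for all $y\in\Z^d$. Its \textit{critical level} is
\[
\ell_c(f)=\sup\big\{\ell:\Pro[\{f>\ell\}\text{ has an unbounded component}]>0\big\}.
\]
For $R\ge2$, we write $\Arm_\ell(R)$ for the event that $\{f>\ell\}$ contains a path from $Q$ to $\partial[-R,R]^d$.
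\end{definition}

Since $\Omega$ is compact, a continuous factor is uniformly bounded, and so $\ell_c(f)$ is finite. By ergodicity, $\{f>\ell\}$ almost surely has an unbounded component for each $\ell<\ell_c(f)$.

\begin{theorem}[Sharpness]\label{t:sharp}
Let $d\ge1$ and let $f$ be a continuous factor. For every $\ell>\ell_c(f)$ there exist $c,C>0$ such that $\Pro[\Arm_\ell(R)]\le Ce^{-cR}$ for all $R\ge2$.
\end{theorem}

Sharpness of level-set percolation is known for many Gaussian fields \cite{Sev22,Mui22} and for planar shot noise fields \cite{LM19}. Those proofs exploit the linear dependence of the field on the noise. Theorem~\ref{t:sharp} allows an arbitrary continuous dependence, with no assumption on the rate of mixing. It applies to $u^m(t)$ for every $t>0$ and every $m$.

\subsection{A general strategy for non-monotone models}\label{ss:strategy}

\subsubsection{The threshold height in place of Russo's formula}
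The \textit{threshold height} of a connection event is the largest level at which the event occurs. It is a maximum of minima of values of the field. Up to a small uniform error, it is therefore a Lipschitz function of the noise for the $\ell^\infty$ norm, and its gradient is bounded in $\ell^1$. This bound is all that we need, and the signs of the partial derivatives play no role.

We use the bound twice. With Talagrand's inequality it gives concentration of threshold heights on the torus. This use of threshold heights and hypercontractivity is due, for Gaussian fields, to Rivera \cite{Riv21} and to Muirhead, Rivera and Vanneuville \cite{MRV}. The bound also controls the total influence of the noise by the derivative in the level, which lets us run the OSSS method of Duminil-Copin, Raoufi and Tassion \cite{DRT19a,DRT19b}. Inequalities of the latter kind were obtained for Gaussian fields from isoperimetry in \cite{Mui22}.

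\subsubsection{A third colour in place of planar duality}
Let $f=u^0(t)$. We cover the torus by three sets. The third consists of the \textit{near-singular zeros}, where $|f|+|\nabla f|$ is small. The first two consist of the remaining points where, roughly speaking, $f\ge0$ and $f\le0$. Because $d\ge3$, one of the three sets must wrap around the torus. This is a classical relative of Lebesgue's covering theorem and of the multi-player game of Hex \cite{Gal79}.

The third set is subcritical, so by symmetry the first wraps with probability bounded below. Along a loop in the first set, either $f$ or $|\nabla f|$ is bounded away from zero. A single step of gradient ascent therefore moves the loop to a strictly positive level, which is the gain we need. Combining a duality on the torus with a sharp threshold theorem is a well-established technique; see \cite{BR06,DKS20}.

\subsubsection{Controlling the near-singular zeros}
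Besides locality and regularity, we need one property of the equation: the noise can move $(f(x),\nabla f(x))$ in every direction. By duality, this follows from backward uniqueness for the adjoint of the linearised equation. It holds for every realisation of the noise, so compactness of $\Omega$ makes it quantitative.

\subsection{Open problems}
Our constant $m_0$ is not explicit and depends on the time interval, whereas simulations suggest that bicontinuity survives coarsening.
\begin{question}
Is there $m_0>0$ such that both phases percolate for all $|m|\le m_0$ and all $t>0$?
\end{question}
The word `bicontinuous' is sometimes taken to mean that each phase forms a single network. We only prove existence.
\begin{question}
Is the unbounded component of each phase unique?
\end{question}
It would also be interesting to allow finitely many functions $\varphi_k$, or to add thermal noise to \eqref{e:ch}. The non-degeneracy assumption is used only in Lemma~\ref{l:jet}.

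\subsection{Outline of the paper}
Section~\ref{s:proof} deduces Theorems~\ref{t:main} and~\ref{t:torus} from Theorem~\ref{t:sharp} and three intermediate propositions. Section~\ref{s:sharp} proves the two sharp threshold results, and Section~\ref{s:sing} treats the near-singular zeros. The appendices contain the analytic and topological facts that we use. We write $|\cdot|$ for the Euclidean norm and $|\cdot|_\infty$ for the maximum norm.

\section{Proof of the main results}\label{s:proof}

Assumption~\ref{as} is in force throughout this section.

\subsection{The solution is a continuous factor}
The following deterministic estimates are proved in Appendix~\ref{a:pde}.

\begin{proposition}\label{p:pde}
Let $0<t_0<t_1$. There is $K\ge1$ such that the following hold for all $\xi,\xi'\in\Omega$, $m,m'\in[-1,1]$ and $t,t'\in[t_0,t_1]$.
\begin{enumerate}[(i)]
\item We have $|u^m_\xi|\le K$ on $[0,t_1]\times\R^d$. The functions $u^m_\xi(t)$ and $\nabla u^m_\xi(t)$ are $K$-Lipschitz.
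\item We have $\|u^m_\xi(t)-u^{m'}_\xi(t')\|_\infty\le K(|m-m'|+|t-t'|)$.
\item If $\xi_{y,k}=\xi'_{y,k}$ whenever $|y-z|_\infty\le r$, then on $z+Q$
\[
|u^m_\xi(t)-u^m_{\xi'}(t)|+|\nabla u^m_\xi(t)-\nabla u^m_{\xi'}(t)|\le Ke^{-r}.
\]
\item The map $\xi\mapsto u^m_\xi(t)$ is a continuous factor, and $u^0_{-\xi}=-u^0_\xi$.
\end{enumerate}
\end{proposition}

\subsection{Sharp thresholds on the torus}
A loop in $\Tor_L$ lifts to a path from some point $x$ to $x+Lw$ with $w\in\Z^d$. We say that the loop \textit{winds in direction $j$} if $w_j\ne0$. For a continuous function $f$ on $\Tor_L$, set
\[
T_{L,j}(f)=\sup\big\{\ell:\{f>\ell\}\text{ contains a loop that winds in direction }j\big\}.
\]

\begin{proposition}\label{p:conc}
Let $f$ be a continuous factor and let $\eta>0$. There exist $C>0$ and deterministic numbers $a_{L,j}$ such that, for all $L\ge3$ and $1\le j\le d$,
\[
\Pro_L\big[|T_{L,j}(f)-a_{L,j}|>\eta\big]\le C/\log L.
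\]
\end{proposition}

This is proved in Section~\ref{ss:conc}. It says nothing about the value of $a_{L,j}$.

\subsection{Near-singular zeros do not wrap}
For $f\in C^1(\R^d)$ and $\delta>0$, let $\Bad_\delta=\{|f|+|\nabla f|<\delta\}$. The next result is proved in Section~\ref{s:sing}.

\begin{proposition}\label{p:bad}
Let $t>0$ and $f=u^0(t)$. There exists $\delta>0$ such that
\[
\Pro_L[\Bad_\delta\text{ contains a non-contractible loop}]\to0\qquad\text{as }L\to\infty.
\]
\end{proposition}

\subsection{From sharp thresholds to bicontinuity}
We first work at the critical composition and at a fixed time.

\begin{proposition}\label{p:fixed}
Let $t>0$ and $f=u^0(t)$. There exist $\eps,C>0$ such that:
\begin{enumerate}[(a)]
\item for every $L\ge2$, the set $\{f>\eps\}$ contains a non-contractible loop with $\Pro_L$-probability at least $1-C/\log L$;
\item $\Pro$-almost surely, $\{f>\eps\}$ has an unbounded component.
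\end{enumerate}
The same statements hold for $-f$.
\end{proposition}

\begin{proof}
By Proposition~\ref{p:pde}(iv), $f$ and $-f$ have the same law under $\Pro$ and under $\Pro_L$, so it is enough to consider $f$. Take $K$ from Proposition~\ref{p:pde} and $\delta$ from Proposition~\ref{p:bad}, and set
\[
\eta=\min\{\delta/4,\ \delta^2/(64K)\}.
\]

\textbf{Step 1: locating the threshold.} Let $G=\{|f|+|\nabla f|>\delta/2\}$. The open sets
\[
A_1=G\cap\{f>-\eta\},\qquad A_2=G\cap\{f<\eta\},\qquad A_3=\Bad_\delta
\]
cover $\Tor_L$. By Lemma~\ref{l:cover}, for some $j\in\{1,2,3\}$ the set $A_j$ contains a loop that winds in direction $j$.

Consider the continuous map $\Phi(x)=x+\nabla f(x)/K$ of $\Tor_L$. It is homotopic to the identity, and since $\nabla f$ is $K$-Lipschitz,
\[
f(\Phi(x))\ge f(x)+|\nabla f(x)|^2/(2K).
\]
Let $x\in A_1$. If $|\nabla f(x)|\ge\delta/4$, then $f(\Phi(x))>-\eta+\delta^2/(32K)\ge\eta$. Otherwise $|f(x)|>\delta/4\ge\eta$. As $f(x)>-\eta$, this forces $f(x)>\eta$, and again $f(\Phi(x))>\eta$. Thus $\Phi(A_1)\subset\{f>\eta\}$.

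Consequently, if $j=1$ then $T_{L,1}(f)\ge\eta$. The same argument for $-f$ shows that if $j=2$ then $T_{L,2}(-f)\ge\eta$. By Proposition~\ref{p:bad} and the sign symmetry,
\[
\Pro_L[T_{L,1}(f)\ge\eta]+\Pro_L[T_{L,2}(f)\ge\eta]\ge1-o(1).
\]
So for each large $L$ there is a deterministic $j\in\{1,2\}$ with $\Pro_L[T_{L,j}(f)\ge\eta]\ge1/3$.

\textbf{Step 2: the torus.} Apply Proposition~\ref{p:conc} with $\eta/4$ in place of $\eta$. For large $L$, Step~1 forces $a_{L,j}\ge3\eta/4$, and hence $\Pro_L[T_{L,j}(f)<\eta/2]\le C/\log L$. This proves (a) for any $\eps\le\eta/3$, after enlarging $C$ to cover small $L$.

\textbf{Step 3: the whole space.} A non-contractible loop lifts to a path that starts in one of $L^d$ unit cubes and moves a distance at least $L$ in some coordinate. By Step~2 and translation invariance, for large $L$,
\[
\Pro_L[\Arm_{\eta/3}(L/4)]\ge\tfrac12L^{-d}.
\]
We can couple $\xi\sim\Pro$ and $\xi'\sim\Pro_L$ so that they agree at all $(z,k)$ with $|z|_\infty<L/2$. By Proposition~\ref{p:pde}(iii), for large $L$ we then have $|f_\xi-f_{\xi'}|\le\eta/12$ on $[-L/4,L/4]^d$. Therefore $\Pro[\Arm_{\eta/4}(L/4)]\ge\frac12L^{-d}$ for all large $L$. Theorem~\ref{t:sharp} now gives $\ell_c(f)\ge\eta/4$, and so (b) holds with $\eps=\eta/5$.
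\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:torus}]
For $s\in[t_0,t_1]$, let $\eps_s$ be given by Proposition~\ref{p:fixed} at time $s$. By Proposition~\ref{p:pde}(ii) there is $r_s\in(0,1]$ such that
\[
\|u^m_\xi(t)-u^0_\xi(s)\|_\infty\le\eps_s/2
\]
for every $\xi\in\Omega$, whenever $t\in[t_0,t_1]$, $|t-s|<r_s$ and $|m|\le r_s$. For such $t$ and $m$, and for either sign,
\[
\{\pm u^0(s)>\eps_s\}\subset\{\pm u^m(t)>\eps_s/2\}.
\]
Cover $[t_0,t_1]$ by finitely many of the intervals $(s-r_s,s+r_s)$. Let $m_0$ and $2\eps$ be the smallest of the corresponding values of $r_s$ and $\eps_s$. The statements about the two phases follow from Proposition~\ref{p:fixed} and a union bound. The statement about the interface then follows from Lemma~\ref{l:interface}. The last sentence of Theorem~\ref{t:main} is obtained by exhausting $(0,\infty)$ with countably many compact intervals.
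\end{proof}

\section{Sharp thresholds without monotonicity}\label{s:sharp}

In this section $f$ is an arbitrary continuous factor. We prove Proposition~\ref{p:conc} and Theorem~\ref{t:sharp}.

\subsection{Lattice approximation and the threshold height}
For $x\in\R^d$, let $[x]\in\Z^d$ be its coordinatewise integer part, which we call the \textit{block} of $x$.

\begin{lemma}\label{l:approx}
For every $\eta>0$ there exist integers $N,r\ge1$, a constant $K$, and functions $X_v:\Omega\to\R$ indexed by $v\in N^{-1}\Z^d$, such that:
\begin{enumerate}[(i)]
\item $X_v(\tau_y\xi)=X_{v+y}(\xi)$ for all $y\in\Z^d$;
\item $X_v$ depends only on the $\xi_{z,k}$ with $|z-[v]|_\infty\le r$ and $k\le r$;
\item $|X_v(\xi)-X_v(\xi')|\le K\sup_{z,k}|\xi_{z,k}-\xi'_{z,k}|$;
\item $|X_v(\xi)-f_\xi(x)|\le\eta$ for all $\xi\in\Omega$ and all $x$ in the cell $v+[0,1/N]^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
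The function $(\xi,x)\mapsto f_\xi(x)$ is uniformly continuous on the compact space $\Omega\times Q$. Choose $N$ so that it oscillates by at most $\eta/2$ on each cell, for every $\xi$. For each of the $N^d$ sites $v$ with $[v]=0$, the Stone--Weierstrass theorem gives a polynomial $X_v$ in finitely many coordinates that is within $\eta/2$ of $\xi\mapsto f_\xi(v)$. Define the other $X_v$ by (i).
\end{proof}

Two sites are \textit{adjacent} if their cells intersect, and lattice paths refer to this adjacency. Property (iv) has two consequences.
\begin{itemize}
\item A continuous path in $\{f>\ell\}$ gives a lattice path in $\{X>\ell-\eta\}$, by following cells that it visits.
\item A lattice path in $\{X>\ell\}$ gives a continuous path in $\{f>\ell-\eta\}$, by joining the centres of consecutive cells.
\end{itemize}
On $\Tor_L$ with $L\ge3$, both operations preserve the homotopy class of a loop.

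\begin{definition}
Let $\Gamma$ be a finite non-empty family of finite non-empty sets of sites. Its \textit{threshold height} is
\[
T_\Gamma=\max_{\gamma\in\Gamma}\ \min_{v\in\gamma}X_v.
\]
\end{definition}

Under $\Pro$ or $\Pro_L$, the height $T_\Gamma$ is a function of finitely many independent uniform variables, which we denote by $\xi_i$. It is $K$-Lipschitz for the $\ell^\infty$ norm. By Rademacher's theorem and $\ell^\infty$--$\ell^1$ duality,
\begin{equation}\label{e:l1}
\sum_i|\partial_iT_\Gamma|\le K\qquad\text{almost everywhere.}
\end{equation}

For an event $A$, let $\Inf_i(A)=\Pro[\mathbf 1_A(\xi)\ne\mathbf 1_A(\xi^i)]$, where $\xi^i$ is obtained from $\xi$ by resampling the coordinate $i$. The next lemma is our substitute for Russo's formula.

\begin{lemma}\label{l:russo}
Let $T=T_\Gamma$. For all $a<b$,
\[
\int_a^b\sum_i\Inf_i(\{T>\ell\})\,d\ell\le K\,\Pro[a<T\le b].
\]
\end{lemma}

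\begin{proof}
Let $h=\max\{a,\min\{T,b\}\}$. The set of $\ell\in(a,b)$ for which exactly one of $T(\xi)$ and $T(\xi^i)$ exceeds $\ell$ has length $|h(\xi)-h(\xi^i)|$. The left-hand side therefore equals $\sum_i\E|h(\xi)-h(\xi^i)|$.

If $U,U'$ are independent and uniform on $[-1,1]$ and $g$ is Lipschitz, then
\[
\E|g(U)-g(U')|\le\int_{-1}^1|g'(s)|\,\Pro[s\text{ lies between }U\text{ and }U']\,ds\le\E|g'(U)|,
\]
because the probability in the integral is at most $1/2$. So the left-hand side is at most $\E\sum_i|\partial_ih|$. The function $h$ is also $K$-Lipschitz for the $\ell^\infty$ norm, so it satisfies \eqref{e:l1}. Moreover, its gradient vanishes almost everywhere on $\{h=a\}\cup\{h=b\}$, where $h$ is extremal. Hence $\sum_i|\partial_ih|\le K\mathbf 1_{a<T<b}$ almost everywhere.
\end{proof}

\subsection{Concentration on the torus}\label{ss:conc}
We use the Gaussian form of Talagrand's inequality \cite{Tal94,CEL12}. There is a universal constant $C_0$ such that, for the standard Gaussian measure on $\R^n$ and every Lipschitz function $g$,
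\begin{equation}\label{e:tal}
\Var(g)\le C_0\sum_i\frac{\|\partial_ig\|_2^2}{1+\log(\|\partial_ig\|_2/\|\partial_ig\|_1)}.
\end{equation}
Terms with $\partial_ig=0$ are omitted.

\begin{proof}[Proof of Proposition~\ref{p:conc}]
Apply Lemma~\ref{l:approx} with $\eta/2$. Let $\Gamma$ be the family of vertex sets of lattice loops in $\Tor_L$ that wind in direction $j$. Then $|T_\Gamma-T_{L,j}(f)|\le\eta/2$. By Chebyshev's inequality, it suffices to show that $\Var(T_\Gamma)\le C/\log L$ under $\Pro_L$.

Write each $\xi_i$ as $2\Psi(\zeta_i)-1$, where $\zeta_i$ is a standard Gaussian variable and $\Psi$ is its distribution function. This change of variables is $1$-Lipschitz, so $T_\Gamma$ becomes a function $g$ of $\zeta$ with $\sum_i|\partial_ig|\le K$. Put $\alpha_i=\|\partial_ig\|_2$ and $\beta_i=\|\partial_ig\|_1$, so that $\sum_i\alpha_i^2\le K^2$ and $\sum_i\beta_i\le K$. The height $T_\Gamma$ is invariant under the $L^d$ integer translations of the torus. Hence $\beta_{z,k}$ does not depend on $z$, and $\beta_i\le KL^{-d}$ for every $i$.

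The indices with $\alpha_i\ge L^{d/4}\beta_i$ contribute at most $4K^2/(d\log L)$ to the sum in \eqref{e:tal}. The others satisfy $\alpha_i^2\le L^{d/2}\beta_i^2\le KL^{-d/2}\beta_i$, so they contribute at most $K^2L^{-d/2}$.
\end{proof}

\subsection{Exponential decay}
Fix $X$ as in Lemma~\ref{l:approx}. For $n\ge1$, let $\mathcal A_n(\ell)$ be the event that $\{X>\ell\}$ contains a lattice path from the block $0$ to the \textit{layer} $\{v:|[v]|_\infty=n\}$. Set
\[
\theta_0=1,\qquad\theta_n(\ell)=\Pro[\mathcal A_n(\ell)],\qquad\Sigma_n(\ell)=\sum_{j=0}^{n-1}\theta_j(\ell).
\]
The function $\theta_n(\ell)$ is non-increasing in both $n$ and $\ell$. We have $\mathcal A_n(\ell)=\{T_{\Gamma_n}>\ell\}$, where $\Gamma_n$ is the family of self-avoiding paths from the block $0$ to the layer $n$ inside $\Lambda_n=\{v:|[v]|_\infty\le n\}$.

The OSSS inequality \cite{OSSS} holds on any finite product of probability spaces; see also \cite{DRT19b}. It states that if an algorithm determines an event $A$, and reveals the coordinate $i$ with probability $\delta_i$, then
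\[
\Var(\mathbf 1_A)\le\sum_i\delta_i\Inf_i(A).
\]

\begin{lemma}\label{l:osss}
There is $C_1=C_1(r,d)$ such that, for all $n\ge1$ and $\ell\in\R$,
\[
\theta_n(\ell)(1-\theta_n(\ell))\le C_1\frac{\Sigma_n(\ell)}n\sum_i\Inf_i(\mathcal A_n(\ell)).
\]
\end{lemma}

\begin{proof}
To \textit{examine} a site $v$ means to reveal the coordinates listed in Lemma~\ref{l:approx}(ii). Given $s\in\{1,\dots,n\}$, first examine all sites of the layer $s$. Then keep examining those sites of $\Lambda_n$ that are adjacent to a site already known to be connected to this layer in $\{X>\ell\}\cap\Lambda_n$. Every path in $\Gamma_n$ meets the layer $s$, so this algorithm determines $\mathcal A_n(\ell)$.

Suppose that $\xi_{z,k}$ is revealed. Then there is a block $y$ with $|y-z|_\infty\le r+1$ and $|y|_\infty\le n$ that either lies in the layer $s$ or is connected to it in $\{X>\ell\}$. For a given $y$, this has probability at most $\theta_j(\ell)$ with $j=\big||y|_\infty-s\big|$. The sum of these bounds over $s$ is at most $2\Sigma_n(\ell)$. Averaging the OSSS inequality over $s$ gives the result with $C_1=2(2r+3)^d$.
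\end{proof}

The next argument is that of \cite[Lemma~3.1]{DRT19a}, in an integrated form that does not require $\theta_n$ to be differentiable.

\begin{lemma}\label{l:decay}
If $\theta_n(\ell_0)\to0$ as $n\to\infty$, then $\theta_n(\ell)$ decays exponentially in $n$ for every $\ell>\ell_0$.
\end{lemma}

\begin{proof}
Choose $n_0\ge1$ with $\theta_{n_0}(\ell_0)\le1/2$. By Lemmas~\ref{l:russo} and~\ref{l:osss}, there is $c>0$ such that, for $n\ge n_0$ and $\ell_0\le a<b$,
\begin{equation}\label{e:diff}
\theta_n(a)-\theta_n(b)\ge c\int_a^b\frac{n\,\theta_n(s)}{\Sigma_n(s)}\,ds.
\end{equation}
Fix $\ell_0<\ell_1<\ell_2<\ell$. Take $a=\ell_0$ and $b=\ell_1$ in \eqref{e:diff}, divide by $n$, and sum over $n_0\le n\le M$. Since $\theta_n/\Sigma_n\ge\log\Sigma_{n+1}-\log\Sigma_n$, we obtain
\[
\sum_{n=n_0}^M\frac{\theta_n(\ell_0)}n\ge c(\ell_1-\ell_0)\big(\log\Sigma_{M+1}(\ell_1)-\log n_0\big).
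\]
The left-hand side is $o(\log M)$, so $\Sigma_n(\ell_1)=n^{o(1)}$.

Next, \eqref{e:diff} and monotonicity give $\theta_n(a)\ge\big(1+c(b-a)n/\Sigma_n(a)\big)\theta_n(b)$. Applying this along finer and finer partitions of $[a,b]$ yields
\[
\theta_n(b)\le\exp\big(-c(b-a)\,n/\Sigma_n(a)\big).
\]
With $(a,b)=(\ell_1,\ell_2)$, this shows that $\sup_n\Sigma_n(\ell_2)<\infty$. With $(a,b)=(\ell_2,\ell)$, it then gives exponential decay.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Apply Lemma~\ref{l:approx} with $\eta=(\ell-\ell_c)/4$, and let $\ell_0=\ell_c+2\eta$. Suppose that $\theta_n(\ell_0)$ does not tend to $0$. Then with positive probability $\{X>\ell_0\}$ contains an infinite self-avoiding path, and so $\{f>\ell_c+\eta\}$ has an unbounded component. This contradicts the definition of $\ell_c$.

By Lemma~\ref{l:decay}, $\theta_n(\ell-\eta)$ therefore decays exponentially. The theorem follows because $\Pro[\Arm_\ell(R)]\le2^d\,\theta_{\lfloor R\rfloor-2}(\ell-\eta)$.
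\end{proof}

\section{Near-singular zeros of the solution}\label{s:sing}

We now fix $t>0$, let $f=u^0(t)$, and prove Proposition~\ref{p:bad}. For $v\in C^1(\R^d)$, write $J_xv=(v(x),\nabla v(x))\in\R^{d+1}$. Let $S_t=e^{-t\Delta^2}$. For a bounded measurable function $a$ on $[0,t]\times\R^d$, let $V_a(s',s)$ be the solution operator from time $s$ to time $s'$ of the linear equation
\begin{equation}\label{e:lin}
\partial_tv+\Delta^2v=\Delta(av).
\end{equation}
Its properties are collected in Lemmas~\ref{l:linear} and~\ref{l:dense}.

\subsection{The noise controls the value and the gradient}
For $i=(z,k)$, write $\varphi_i=\varphi_k(\cdot-z)$.

\begin{lemma}\label{l:jet}
For every bounded measurable $a$ and every $x\in\R^d$, the vectors $J_xV_a(t,0)\varphi_i$, for $i\in\Z^d\times\N$, span $\R^{d+1}$.
\end{lemma}

\begin{proof}
Suppose that some $\lambda\ne0$ is orthogonal to all of these vectors. The $\varphi_i$ span a dense subspace of $L^2(\R^d)$, and $J_xV_a(t,s)$ is bounded on $L^2$ for $s<t$ by Lemma~\ref{l:linear}(ii). So $\lambda\cdot J_xV_a(t,0)=0$ on $L^2$. For $0<h<t$, the operator $V_a(t-h,0)$ has dense range by Lemma~\ref{l:dense}. Therefore
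\begin{equation}\label{e:ann}
\lambda\cdot J_xV_a(t,t-h)=0\qquad\text{on }L^2(\R^d).
\end{equation}

The kernel of $S_1$ and its $d$ partial derivatives are linearly independent. We can thus choose $\psi_0,\dots,\psi_d\in C_c^\infty(\R^d)$ such that the vectors $J_0S_1\psi_j$ form a basis of $\R^{d+1}$. Let
\[
v_j=V_a(t,t-h)\big[\psi_j(h^{-1/4}(\cdot-x))\big].
\]
In Duhamel's formula \eqref{e:duh} for $v_j$, the integral term is $O(h^{1/2})$ and its gradient is $O(h^{1/4})$, by \eqref{e:kernel}. The other term is a rescaling of $S_1\psi_j$. Hence
\[
\big(v_j(x),\,h^{1/4}\nabla v_j(x)\big)=J_0S_1\psi_j+O(h^{1/2}).
\]
For small $h$ the vectors $J_xv_j$ therefore form a basis, which contradicts \eqref{e:ann}.
\end{proof}

\subsection{A small-ball estimate}
For $z\in\Z^d$, let $g_z=\min_{z+Q}(|f|+|\nabla f|)$.

\begin{lemma}\label{l:ball}
There is $C>0$ such that $\Pro[g_0\le\delta]\le C\delta$ for all $\delta\in(0,1)$.
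\end{lemma}

\begin{proof}
For $\xi,\xi'\in\Omega$, the difference $u^0_\xi-u^0_{\xi'}$ solves \eqref{e:lin} with the coefficient
\begin{equation}\label{e:secant}
a_{\xi,\xi'}=\int_0^1F''\big(su^0_\xi+(1-s)u^0_{\xi'}\big)\,ds,
\end{equation}
which is uniformly bounded. Define
\[
M_i(\xi,\xi',x)=J_xV_{a_{\xi,\xi'}}(t,0)\varphi_i.
\]
By Lemma~\ref{l:cont}, each $M_i$ is continuous on $\Omega\times\Omega\times Q$. For a set $I$ of $d+1$ indices, let $M_I$ be the square matrix with columns $M_i$, $i\in I$. If $\xi$ and $\xi'$ agree outside $I$, then
\begin{equation}\label{e:matrix}
J_xf_\xi-J_xf_{\xi'}=M_I(\xi,\xi',x)\,(\xi_I-\xi'_I).
\end{equation}

Fix $(\xi^0,x^0)\in\Omega\times Q$. By Lemma~\ref{l:jet}, there is a set $I$ such that $M_I(\xi^0,\xi^0,x^0)$ is invertible. By continuity, there are an open neighbourhood $U\times W$ of $(\xi^0,x^0)$ and a constant $C'$ such that $\|M_I(\xi,\xi',x)^{-1}\|\le C'$ for all $\xi,\xi'\in U$ and $x\in W$.

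Let $x\in W$, and condition on the coordinates outside $I$. By \eqref{e:matrix}, the set of $\xi_I\in[-1,1]^{d+1}$ for which $\xi\in U$ and $|J_xf_\xi|\le\delta$ has diameter at most $2C'\delta$. Hence
\[
\Pro[\xi\in U,\ |J_xf|\le\delta]\le(2C'\delta)^{d+1}.
\]
Finitely many of the sets $U\times W$ cover the compact space $\Omega\times Q$. It follows that
\[
\sup_{x\in Q}\Pro[|J_xf|\le\delta]\le C''\delta^{d+1}\qquad\text{for all }\delta>0.
\]
Finally, take a $\delta$-net of $Q$ with $O(\delta^{-d})$ points. If $g_0\le\delta$, then Proposition~\ref{p:pde}(i) shows that $|J_xf|\le(1+2K)\delta$ at some point $x$ of the net. A union bound completes the proof.
\end{proof}

\subsection{A Peierls argument}

\begin{proof}[Proof of Proposition~\ref{p:bad}]
Let $r$ be a large integer and let $\delta=Ke^{-r}$, with $K$ as in Proposition~\ref{p:pde}. Let $\tilde g_z$ be the value that $g_z$ takes after all $\xi_{y,k}$ with $|y-z|_\infty>r$ have been set to zero. By Proposition~\ref{p:pde}(iii), $|\tilde g_z-g_z|\le\delta$ for every $\xi$.

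Call $y\in\Z^d$ \textit{bad} if $\tilde g_z\le2\delta$ for some $z\in ry+\{0,\dots,r-1\}^d$. Then:
\begin{itemize}
\item if $x\in\Bad_\delta$, the point $[x/r]$ is bad;
\item by Lemma~\ref{l:ball}, $\Pro[y\text{ is bad}]\le p:=3CKr^de^{-r}$;
\item the states of points at mutual $|\cdot|_\infty$-distance at least $3$ depend on disjoint sets of coordinates.
\end{itemize}
Fix $r$ so large that $3^dp^{5^{-d}}\le1/2$.

Let $L$ be large and let $n=\lfloor L/(4r)\rfloor$. Suppose that $\Bad_\delta$ contains a non-contractible loop. At the cost of a factor $L^d$ in probability, we may assume that the loop has a lift starting in $[0,1)^d$. There is then a sequence of $n$ distinct bad points, starting at $0$, in which consecutive points are at $|\cdot|_\infty$-distance $1$.

This event involves only coordinates with $|z|_\infty<L/2$, so it has the same probability under $\Pro_L$ as under $\Pro$. There are at most $3^{dn}$ possible sequences, and each contains at least $5^{-d}n$ points at mutual distance at least $3$. The probability in the proposition is therefore at most
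\[
L^d\big(3^dp^{5^{-d}}\big)^n\le L^d2^{-n},
\]
which tends to $0$.
\end{proof}

\appendix

\section{Basic properties of the Cahn--Hilliard flow}\label{a:pde}

The material in this appendix is essentially known. We include proofs because we need estimates that are uniform over $\Omega$. All times lie in a fixed interval $[0,T]$, and constants may depend on $T$.

\subsection{The linear equation}
The kernel of $S_t$ is $p_t(y)=t^{-d/4}p_1(t^{-1/4}y)$. Shifting the contour in the Fourier integral shows that every derivative of $p_1$ decays faster than any exponential. Hence, for $j\ge0$ and $1\le q\le\infty$,
\begin{equation}\label{e:kernel}
\big\|e^{|y|}\nabla^jp_t(y)\big\|_{L^q(dy)}\le C\,t^{-\frac j4-\frac d4(1-\frac1q)}.
\end{equation}
For bounded measurable $a$ and $h$, consider the equation
\begin{equation}\label{e:duh}
v(t)=S_{t-s}v(s)+\int_s^t\Delta S_{t-\sigma}\big(av+h\big)(\sigma)\,d\sigma.
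\end{equation}
With $h=0$ this is the mild form of \eqref{e:lin}. Since $\sigma^{-1/2}$ is integrable at $0$, Picard iteration then defines bounded operators $V_a(t,s)$ on each $L^q$. They satisfy $V_a(t,s)V_a(s,s')=V_a(t,s')$. For $z\in\R^d$ we use the weighted norm
\[
\|v\|_{(z)}=\operatorname*{ess\,sup}_xe^{-|x-z|}|v(x)|.
\]

\begin{lemma}\label{l:linear}
The following hold, with constants that depend only on $d$, $T$ and $\|a\|_\infty$.
\begin{enumerate}[(i)]
\item If $v$ is a bounded solution of \eqref{e:duh}, then $v(t)\in C^1$ for $t>s$, and for every $z$,
\[
\|v(t)\|_{(z)}+(t-s)^{1/4}\|\nabla v(t)\|_{(z)}\le C\Big(\|v(s)\|_{(z)}+\sup_\sigma\|h(\sigma)\|_{(z)}\Big).
\]
\item For fixed $s<t$, the operator $V_a(t,s)$ is bounded from $L^2$ to $C^1_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:kernel} with $q=1$, we have $\|\nabla^jS_\sigma w\|_{(z)}\le C\sigma^{-j/4}\|w\|_{(z)}$. Gronwall's lemma with the kernel $\sigma^{-1/2}$ gives the bound on $v$. Differentiating \eqref{e:duh} then gives the continuity of $\nabla v$ and the bound on it, because $\sigma^{-3/4}$ is integrable. This proves (i).

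By Young's inequality, \eqref{e:kernel} and \eqref{e:duh}, the operator $V_a(t,s)$ maps $L^q$ to $L^{q'}$ whenever $0\le\frac d4(\frac1q-\frac1{q'})<\frac12$. Splitting $[s,t]$ into finitely many intervals, we pass in this way from $L^2$ to $L^\infty$. On one further interval, (i) takes us from $L^\infty$ to $C^1_b$.
\end{proof}

The next lemma is the classical backward uniqueness argument based on the Dirichlet quotient; see \cite{BT73}.

\begin{lemma}\label{l:dense}
For every $s>0$, the operator $V_a(s,0)$ has dense range in $L^2(\R^d)$.
\end{lemma}

\begin{proof}
We show that the adjoint is injective. Let $\psi\in L^2$ be non-zero, and put $b(\sigma)=a(s-\sigma)$. Transposing the Picard series term by term gives $V_a(s,0)^*\psi=w(s)$, where $w\in C([0,s];L^2)$ is the mild solution of
\[
w'+\Delta^2w=b\,\Delta w,\qquad w(0)=\psi.
\]
The same series gives $\|\Delta w(\sigma)\|_2\le C\sigma^{-1/2}\|\psi\|_2$. Choose $\sigma_0\in(0,s)$ with $w(\sigma_0)\ne0$. On $[\sigma_0,s]$ the right-hand side $g=b\Delta w$ is bounded in $L^2$, and $w(\sigma_0)\in H^2$. By $L^2$ maximal regularity, $w$ belongs to $L^2(H^4)\cap H^1(L^2)$ on this interval.

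As long as $w\ne0$, let $\Lambda=\|\Delta w\|_2^2/\|w\|_2^2$ and $e=(\Delta^2-\Lambda)w$. Then $\langle e,w\rangle=0$ and $\|g\|_2\le C\sqrt\Lambda\,\|w\|_2$. Therefore
\[
\Lambda'=\frac{2\langle e,\,g-e\rangle}{\|w\|_2^2}\le\frac{\|g\|_2^2}{2\|w\|_2^2}\le C\Lambda,
\qquad
(\log\|w\|_2)'\ge-\Lambda-C\sqrt\Lambda.
\]
So $\Lambda$ stays bounded, and $\|w\|_2$ cannot reach zero on $[\sigma_0,s]$.
\end{proof}

\subsection{Uniform bounds}
A mild solution of \eqref{e:ch} is a solution of
\begin{equation}\label{e:mild}
u(t)=S_tu(0)+\int_0^t\Delta S_{t-\sigma}F'(u(\sigma))\,d\sigma.
\end{equation}
By contraction in $L^\infty$, there is a unique bounded solution up to a time $t_*>0$, where $t_*$ and the bound depend only on $\|u(0)\|_\infty$. The solution can be continued for as long as it stays bounded. A bound in $C^j$ on an interval $[s,T]$ gives, through \eqref{e:mild} started at time $s$, a bound in $C^{j+1}$ on $[s',T]$ for every $s'>s$. So a bounded solution is smooth for $t>0$, and away from $t=0$ all of its derivatives are bounded in terms of $\|u\|_\infty$.

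For the quartic potential, global well-posedness on $\R^3$ for non-decaying data is due to Pennant and Zelik \cite{PZ13}. The proof below is a version of their weighted energy method.

\begin{lemma}\label{l:bound}
Under Assumption~\ref{as}, the solution exists on $[0,T]$ and is bounded there by a constant that depends only on $d$, $F$, $T$ and a bound on $\|u(0)\|_\infty$.
\end{lemma}

\begin{proof}
If $F''$ is bounded, this follows from \eqref{e:mild} and Gronwall's lemma. So let $d=3$ and $F(u)=\frac14(u^2-1)^2$. We work on the part of $[t_*,T]$ on which the solution exists.

Let $\mu=-\Delta u+F'(u)$. For $\kappa\in(0,1]$ and $z\in\R^3$, define
\[
\rho(x)=\exp\big(-\sqrt{1+\kappa^2|x-z|^2}\big),\qquad
E_z=\int\rho\,\big(\tfrac12|\nabla u|^2+F(u)+1\big),\qquad
\bar E=\kappa^3\sup_zE_z.
\]
We have $\bar E(t_*)\le M$ for a constant $M$ that does not depend on $\kappa$. Let $\|\cdot\|$ denote the norm of $L^2(\rho\,dx)$. Since $|\nabla\rho|\le\kappa\rho$ and $|\nabla^2\rho|\le C\kappa^2\rho$, integration by parts gives
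\begin{equation}\label{e:energy}
\begin{aligned}
\frac{dE_z}{dt}&=-\|\nabla\mu\|^2-\int\mu\,\nabla\rho\cdot\nabla\mu+\int\nabla(\nabla\rho\cdot\nabla u)\cdot\nabla\mu\\
&\le-\tfrac12\|\nabla\mu\|^2+C\kappa^2\big(\|\mu\|^2+\|\nabla^2u\|^2+\|\nabla u\|^2\big).
\end{aligned}
\end{equation}
Next we use $\nabla\Delta u=F''(u)\nabla u-\nabla\mu$ and $F''\ge-1$. Another integration by parts gives
\[
\|\nabla^2u\|^2\le\|\nabla u\|^2+\|\nabla u\|\,\|\nabla\mu\|+\|\nabla u\|\,\|\nabla^2u\|,
\]
and so $\|\nabla^2u\|^2\le4\|\nabla u\|^2+\|\nabla\mu\|^2$.

To bound $\|\mu\|$, let $\kappa\le\beta\le1$. Let $\chi$ be a standard mollifier, rescaled so that it is supported in the ball of radius $R=\beta/\kappa\ge1$. The weight $\rho$ changes by at most a factor $e$ over a distance $R$, so
\[
\|\mu-\mu*\chi\|^2\le eR^2\|\nabla\mu\|^2.
\]
Moreover $\mu*\chi=-u*\Delta\chi+F'(u)*\chi$, and $|u|+|F'(u)|\le C(1+F(u))$. Hence $|\mu*\chi|\le C\beta^{-3}\bar E$ everywhere. Together these bounds give
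\[
\kappa^2\|\mu\|^2\le C\beta^2\|\nabla\mu\|^2+C\beta^{-6}\kappa^{-1}\bar E^2.
\]
Fix $\beta$ so small that, for all $\kappa\le\beta$, the terms in $\|\nabla\mu\|^2$ are absorbed in \eqref{e:energy}. Multiplying by $\kappa^3$, integrating in time and taking the supremum over $z$, we get
\[
\bar E(t)\le M+C\kappa^2\int_{t_*}^t(\bar E+\bar E^2)\,d\sigma.
\]
If $\kappa$ is small enough in terms of $M$ and $T$, this implies that $\bar E\le2M$ up to time $T$.

Thus $u(t)$ is bounded in $H^1(z+Q)$, and hence in $L^6(z+Q)$, uniformly in $z$ and $t$. It follows that $F'(u)$ is uniformly bounded in $L^2(z+Q)$. By \eqref{e:kernel} with $j=q=2$,
\[
\|\Delta S_\sigma w\|_\infty\le C\sigma^{-7/8}\sup_z\|w\|_{L^2(z+Q)}.
\]
As $\sigma^{-7/8}$ is integrable, \eqref{e:mild} started at time $t_*$ gives the required bound on $\|u\|_\infty$. In particular the solution exists up to time $T$.
\end{proof}

\subsection{Dependence on the noise}

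\begin{proof}[Proof of Proposition~\ref{p:pde}]
The initial data \eqref{e:data} are uniformly bounded. Lemma~\ref{l:bound} and the smoothing estimates above therefore give (i), as well as a bound on $\partial_tu$ for $t\in[t_0,t_1]$.

The difference of two solutions $u$ and $u'$ solves \eqref{e:lin} with a uniformly bounded coefficient, as in \eqref{e:secant}. By Lemma~\ref{l:linear}(i), for $0<t\le t_1$ and every $z$,
\begin{equation}\label{e:lip}
\|u(t)-u'(t)\|_{(z)}+t^{1/4}\|\nabla u(t)-\nabla u'(t)\|_{(z)}\le C\|u(0)-u'(0)\|_{(z)}.
\end{equation}
Taking the supremum over $z$ gives the dependence on $m$ in (ii). In the setting of (iii), the initial data agree within distance $r$ of $z$, so the right-hand side of \eqref{e:lip} is at most $Ce^{-r}$.

Finally, since $\sum_k\|\varphi_k\|_\infty<\infty$, the map $\xi\mapsto u(0)$ is continuous from $\Omega$ to the norm $\|\cdot\|_{(0)}$. The continuity in (iv) now follows from \eqref{e:lip}. The translation and sign symmetries follow from uniqueness, because $F'$ is odd.
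\end{proof}

\begin{lemma}\label{l:cont}
For each $i$, the function $M_i(\xi,\xi',x)=J_xV_{a_{\xi,\xi'}}(t,0)\varphi_i$ is continuous on $\Omega\times\Omega\times Q$.
\end{lemma}

\begin{proof}
The derivative $F'''$ is bounded on the range of the solutions. So by \eqref{e:lip}, the coefficient $a_{\xi,\xi'}$ depends continuously on $(\xi,\xi')$ in the norm $\sup_{\sigma\le t}\|\cdot\|_{(0)}$.

Let $v$ and $\tilde v$ solve \eqref{e:lin} with the same initial condition $\varphi_i$, and with two such coefficients $a$ and $\tilde a$. Then $v-\tilde v$ solves \eqref{e:duh} with zero initial condition and with $h=(a-\tilde a)\tilde v$. The function $\tilde v$ is uniformly bounded. By Lemma~\ref{l:linear}(i), $v(t)$ therefore depends continuously on $(\xi,\xi')$ in $C^1(Q)$, which proves the lemma.
\end{proof}

\section{Two topological lemmas}\label{a:top}

The first lemma is the cup product argument of Lusternik--Schnirelmann theory.

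\begin{lemma}\label{l:cover}
Let $d\ge3$, and let $A_1,A_2,A_3$ be open sets that cover $\Tor_L$. For some $j\in\{1,2,3\}$, the set $A_j$ contains a loop that winds in direction $j$.
\end{lemma}

\begin{proof}
Suppose not. Then for each $j$ the closed form $dx_j$ has zero integral along every loop in $A_j$, so $dx_j=dg_j$ on $A_j$ for some smooth function $g_j$. Choose open sets $A_j'$ that still cover $\Tor_L$ and satisfy $\overline{A_j'}\subset A_j$. Choose also $\chi_j\in C_c^\infty(A_j)$ equal to $1$ on $A_j'$.

The form $\omega_j=dx_j-d(\chi_jg_j)$ vanishes on $A_j'$, so $\omega_1\wedge\omega_2\wedge\omega_3=0$ everywhere. But this product is cohomologous to $dx_1\wedge dx_2\wedge dx_3$, which is not exact.
\end{proof}

\begin{lemma}\label{l:interface}
Let $d\ge2$ and let $f\in C(\R^d)$. If $\{f>0\}$ and $\{f<0\}$ each have an unbounded component, then so does $\{f=0\}$.
\end{lemma}

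\begin{proof}
Let $U$ and $V$ be unbounded components of $\{f>0\}$ and $\{f<0\}$ respectively. Let $W$ be the component of $\R^d\setminus\overline U$ that contains $V$. Then $\partial W\subset\partial U\subset\{f=0\}$.

The closed sets $\overline W$ and $\R^d\setminus W$ are connected and cover $\R^d$. Since $\R^d$ is unicoherent, their intersection $\partial W$ is connected. If $\partial W$ were contained in a ball, the complement of that ball would lie either inside $W$ or outside $W$. The first is impossible because $U$ is unbounded, and the second because $V$ is unbounded.
\end{proof}

\end{document}
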